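\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bu}{\mathbf{1}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
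\newcommand{\PP}{\mathbb{P}}
\newcommand{\BD}{\mathbb{BD}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ialg}{\mathcal{A}\mathrm{lg}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Euc}{\mathrm{Euc}}
\newcommand{\fil}{\mathrm{fil}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\begin{document}
\title{Poisson additivity for Hopf operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derived Boardman--Vogt tensor product of the Hopf operads $\PP_m$ and $\PP_n$ is $\PP_{m+n}$, for all integers $m,n$ and over every commutative ring. More generally, a reduced Hopf operad $\cQ$ with perfect terms satisfies $\cQ\otimes\PP_n\simeq\PP_{m+n}$ if and only if it is a quantization of $\PP_m$. The Poisson additivity theorem of Safronov and Rozenblyum is the case of the associative operad in characteristic zero. We also deform the equivalence in two parameters and lift it to the sphere spectrum.
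\end{abstract}
\maketitle

\section*{Introduction}

The subject of this paper is the equivalence of symmetric monoidal $\infty$-categories
\[\ialg_{\PP_{m+n}}\simeq \ialg_{\PP_m}(\ialg_{\PP_n}),\]
where $\PP_n$ denotes the operad of Poisson algebras with a bracket of homological degree $n-1$. We establish it for all integers $m,n$ over any commutative ring $k$, and we determine which other operads can take the place of $\PP_m$.

\subsection*{Hopf operads}

The $\infty$-category of $\PP_n$-algebras is not linear, so the right-hand side needs an explanation. Algebras over an operad are enriched in cocommutative coalgebras (an idea going back to Sweedler, see \cite{LG}), and therefore a Hopf operad $\cQ$ can act on them. If the terms of $\cQ$ are perfect, their duals are commutative algebras, and an action on a $\PP_n$-algebra $A$ is a coherent system of morphisms of $\PP_n$-algebras
\[A^{\otimes r}\longrightarrow \cQ(r)^\vee\otimes A.\]
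Such structures are governed by a Hopf operad $\cQ\otimes\PP_n$. This is a derived version of the Boardman--Vogt tensor product of Hopf operads, for which see \cite[Appendix C]{Bu}. When $\cQ$ consists of chains on a topological operad, one gets the usual algebras over that operad in $\ialg_{\PP_n}$. We always assume that $\cQ$ is reduced, i.e.\ $\cQ(0)\simeq\cQ(1)\simeq k$.

\subsection*{Poisson additivity}

Over a field of characteristic zero, Safronov \cite{Sa} and, independently, Rozenblyum proved that $\ialg_{\PP_{n+1}}\simeq\ialg_{\E_1}(\ialg_{\PP_n})$. By iteration, $\E_m$-algebras in $\PP_n$-algebras are $\PP_{m+n}$-algebras. Let us call a Hopf operad a \emph{quantization} of $\PP_m$ if it has a filtration, finite in each arity, whose associated graded is $\PP_m$ with the bracket in weight $1$. Examples are $\PP_m$ itself and, for $m\geq 0$, the operad $\E_m$. Our main result is contained in Theorems \ref{thm:poisson} and \ref{thm:anybase} and Proposition \ref{prop:diagrams}.

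\begin{theorem}
Let $k$ be a commutative ring and $m\in\Z$. Let $\cQ$ be a reduced Hopf operad with perfect terms or a reduced topological operad. The following are equivalent:
\begin{enumerate}
\item $\cQ\otimes\PP_n\simeq\PP_{m+n}$ as Hopf operads for every $n\in\Z$.
\item $\cQ\otimes\PP_n\simeq\PP_{m+n}$ as Hopf operads for some $n\in\Z$.
\item $\cQ$ (respectively, its operad of chains) is a quantization of $\PP_m$.
\end{enumerate}
If $m\neq 0,1$, they hold if and only if $H_\bullet(\cQ)\cong\PP_m$. Under these conditions there is a symmetric monoidal equivalence
\[\ialg_{\PP_{m+n}}\simeq\ialg_{\cQ}(\ialg_{\PP_n})\]
which fits into commutative diagrams
\[
\xymatrix@C=1.6em{
\ialg_{\PP_{m+n}} \ar[d] \ar[r]^-{\sim} & \ialg_\cQ(\ialg_{\PP_n}) \ar[d] &
\ialg_{\PP_{m+n}} \ar[r]^-{\sim} & \ialg_\cQ(\ialg_{\PP_n}) \\
\ialg_{\Comm} & \ialg_{\PP_n} \ar[l] &
\ialg_{\Lie} \ar[r]^-{\sim} \ar[u]^{\Sym} & \ialg_\cQ(\ialg_{\Lie}). \ar[u]_{\Sym}
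}
\]
\end{theorem}

In characteristic zero, $\E_m$ is formal as a Hopf operad for $m\geq 2$ (see \cite{FW}), so the case $\cQ=\PP_m$ can be deduced from \cite{Sa} when $m\geq2$ or $n\geq 2$. This leaves out $m,n\leq 1$, for instance ordinary Poisson algebras in ordinary Poisson algebras, and it does not work integrally. Our proof uses neither formality nor \cite{Sa}. For $\cQ=\E_1$ we obtain an equivalence between the same $\infty$-categories as Safronov, with the same two diagrams, but we do not compare it with his brace functor.

Here is the outline of the proof. We single out the \emph{Euclidean} operads by a linear form of the Fadell--Neuwirth fibration \cite{FN}; the condition is akin to Lurie's coherence \cite[Section 3.3.1]{HA}. We then show that $\cP\otimes\cQ$ is Euclidean if and only if both $\cP$ and $\cQ$ are. For this we restate the condition in terms of invariants $K(p)$ which are multiplicative under the tensor product. They are built from Pirashvili's functor $t$ and cross effects \cite{Pi1,Pi2}; see \cite{Ho} for the role of $t$ in the cohomology of operads. For $p=2$, multiplicativity is a stable form of the join formula for binary operations of Fiedorowicz and Vogt \cite{FV}, see also \cite{SY}. Finally, the weight grading forces the Euclidean operad $\cQ\otimes\PP_n$ to be a Poisson operad. This step follows the principle that purity implies formality \cite{CiH}.

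\subsection*{Quantization}

For $n\geq0$ the Beilinson--Drinfeld operad $\BD_n^\hbar$ is $\E_n$ at $\hbar=1$ and $\PP_n$ at $\hbar=0$. Rozenblyum has announced an additivity theorem for associative algebras in $\BD_n$-algebras (see \cite[Section 5.1]{MS} and \cite[Conjecture 4.6]{CC}). Since we allow the outer operad to be a Hopf operad, it can carry a parameter of its own. The next statement is Corollary \ref{cor:BD}.

\begin{theorem}
For $m,n\geq 0$ there is an equivalence of bifiltered Hopf operads
\[\BD_m^{\hbar_1}\otimes\BD_n^{\hbar_2}\simeq\BD_{m+n}^{\hbar_1\hbar_2}.\]
\end{theorem}

At $(\hbar_1,\hbar_2)=(1,1)$ this is the Dunn--Lurie theorem, which is an input to the proof. On the line $\hbar_1=1$ it is the statement announced by Rozenblyum. What we add is the second parameter, and with it the point $(0,0)$, where we get $\PP_m\otimes\PP_n\simeq\PP_{m+n}$.

This theorem holds over the sphere spectrum. We also lift all the Hopf operads $\PP_n$, $n\in\Z$, to the sphere spectrum and show that conditions (1)--(3) above remain equivalent over any stable base. Related Poincar\'e--Birkhoff--Witt theorems for operads in spectra are proved in \cite{ABH}.

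\subsection*{Notations}

\begin{itemize}
\item All constructions are derived. We write $\cS$ for spaces, $\Sp$ for spectra and $\Mod_k$ for the derived $\infty$-category of a commutative ring $k$.

\item A \emph{base} is a stable presentably symmetric monoidal $\infty$-category $\cV$, with unit $\bu$. Morphisms of bases are symmetric monoidal functors preserving colimits.

\item $\Gr(\cV)$ and $\Fil(\cV)$ are the bases of graded and of decreasingly filtered objects, and $V(w)$ is $V\in\cV$ placed in weight $w$. We identify $V$ with $V(0)$. The underlying object of a graded or filtered object $X$, i.e.\ its colimit, is $|X|$.

\item Operads have one color. The operad $\PP_n$ over $k$ is generated by a unit, a commutative product $\mu$ and a bracket $\lambda$ with $\lambda^{(12)}=(-1)^n\lambda$. Its coproduct is $\Delta\mu=\mu\otimes\mu$, $\Delta\lambda=\lambda\otimes\mu+\mu\otimes\lambda$. We have $\PP_n=\Comm\circ\Lie_n$, where $\Lie_n$ is the shifted Lie operad generated by $\lambda$, and $\PP_n(r)$ is free of rank $r!$. We write $\PP_n^{\gr}$ when $\lambda$ is given weight $1$.
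\end{itemize}

\section{Hopf operads}

\subsection{Families of operads}

Enriched $\infty$-operads and their algebras are understood as in \cite{CH,Ha}, and we use the following standard properties. Sifted colimits of operads are computed aritywise. A symmetric monoidal left adjoint and its right adjoint induce an adjunction on operads. The space of $\cO$-algebra structures on $A$ is $\Map(\cO,\End_A)$, and the free algebra on $A$ is $\bigoplus_r(\cO(r)\otimes A^{\otimes r})_{hS_r}$. Over a field of characteristic zero, $\ialg_\cO$ is the localization of the category of strict algebras, as in \cite{Sa}.

An operad $\cO$ in a Cartesian monoidal $\infty$-category is \defterm{reduced} if $\cO(0)$ and $\cO(1)$ are terminal. A \defterm{Hopf operad} over a base $\cV$ is an operad in counital cocommutative coalgebras in $\cV$. It is \defterm{dualizable} if all its terms are dualizable in $\cV$.

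Reduced operads in spaces form a full subcategory of the $\infty$-category of $\infty$-operads. The latter has a closed symmetric monoidal structure $\otimes$ \cite[Section 2.2.5]{HA}.

\begin{lm}
If $\cP$ and $\cQ$ are reduced operads in spaces, then so is $\cP\otimes\cQ$, and $\E_0\otimes\cQ\simeq\cQ$.
\end{lm}
\begin{proof}
The functor $\E_0\otimes-$ is the localization onto unital $\infty$-operads \cite[Proposition 2.3.1.9]{HA}. This gives the second claim and shows that $\cP\otimes\cQ$ is unital. Algebras over a unital $\infty$-operad in $(\cS,\sqcup)$ are functors from its underlying $\infty$-category to $\cS$ \cite[Proposition 2.4.3.9]{HA}. Let $\cD$ be the underlying $\infty$-category of $\cP\otimes\cQ$. Then evaluation at the distinguished object is an equivalence $\Fun(\cD,\cS)\simeq\ialg_\cP(\ialg_\cQ(\cS,\sqcup))\simeq\cS$. By the Yoneda lemma, $\cD$ is equivalent to a point.
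\end{proof}

Fix a base $\cV$ and let $\cA$ be the essentially small $\infty$-category of dualizable commutative algebras in $\cV$. Its initial object is $\bu$ and its coproduct is $\otimes$.

\begin{defn}
A \defterm{family} over $\cV$ is a functor $R\mapsto\cQ_R$ from $\cA$ to reduced operads in spaces. The tensor product of families is given by $(\cP\otimes\cQ)_R=\cP_R\otimes\cQ_R$.
\end{defn}

Equivalently, a family is a reduced operad in $\Fun(\cA,\cS)$. Let $C$ be the colimit-preserving functor from $\Fun(\cA,\cS)$ to cocommutative coalgebras in $\cV$ which sends $\Map(R,-)$ to $R^\vee$. It preserves finite products, because it does so on corepresentable functors and products distribute over colimits on both sides. Its right adjoint is $y(D)(R)=\Map(R^\vee,D)$, and $Cy(D)\simeq D$ if $D$ is dualizable.

Thus a family $\cQ$ has a reduced Hopf operad of \defterm{chains} $C\cQ$. A dualizable reduced Hopf operad $\cO$ gives the family $y(\cO)$, whose chains are $\cO$. A reduced operad in spaces gives a constant family, whose chains are the usual ones.

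For a morphism of bases $u\colon\cV\to\cV'$, let $u\cQ$ be the left Kan extension of $\cQ$ along $u\colon \cA\to\cA'$.

\begin{lm}\label{lm:basechange}
The functor $u\cQ$ is a family over $\cV'$. There are natural equivalences $C(u\cQ)\simeq uC\cQ$ and $u(\cP\otimes\cQ)\simeq u\cP\otimes u\cQ$, and $uy(\cO)\simeq y(u\cO)$ for dualizable $\cO$.
\end{lm}
\begin{proof}
The value of $u\cQ$ at $R'$ is a colimit over $\cA\times_{\cA'}\cA'_{/R'}$. This $\infty$-category has finite coproducts, so it is sifted. Hence the colimit is computed aritywise and commutes with $\otimes$. The remaining claims hold because left Kan extension preserves colimits and sends $\Map(R,-)$ to $\Map(uR,-)$.
\end{proof}

\subsection{Operadic algebras}

For a family $\cQ$ and a functor $\cD$ from $\cA$ to symmetric monoidal $\infty$-categories, we define
\[\ialg_\cQ(\cD)=\int_{R\in\cA}\ialg_{\cQ_R}(\cD_R).\]
This is the $\infty$-category of natural maps of $\infty$-operads $\cQ_R\to\cD_R$, with the pointwise tensor product. For a constant family it is $\ialg_\cQ(\cD_\bu)$. By adjunction, $\ialg_{u\cQ}(\cD')\simeq\ialg_\cQ(\cD'\circ u)$.

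Given a morphism of bases $\cV\to\cW$, put $\cW_R=\Mod_R(\cW)$. We write $\ialg_\cQ(\cW)$ when $\cD_R=\cW_R$, and $\ialg_\cQ(\ialg_\cP(\cW))$ when $\cD_R=\ialg_\cP(\cW_R)$. We drop $\cW$ if $\cW=\cV$. For $\cQ=y(\cO)$ the Yoneda lemma turns the operations into morphisms $A^{\otimes r}\to\cO(r)^\vee\otimes A$, as in the introduction.

\begin{prop}\label{prop:algebras}
Let $\cP$ and $\cQ$ be families.
\begin{enumerate}
\item The symmetric monoidal $\infty$-category $\ialg_\cQ(\cW)$ is that of algebras in $\cW$ over the Hopf operad $C\cQ$.
\item There is a natural symmetric monoidal equivalence
\[\ialg_\cQ(\ialg_\cP(\cW))\simeq\ialg_{\cQ\otimes\cP}(\cW).\]
\item If $\cP\to\cP'$ is an equivalence on chains, so is $\cQ\otimes\cP\to\cQ\otimes\cP'$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The unit $\cQ\to yC\cQ$ gives maps of Hopf operads over $R$ from the $R$-linear chains on $\cQ_R$ to $R\otimes C\cQ$. Extension of scalars followed by restriction along these maps is a symmetric monoidal functor from $C\cQ$-algebras to $\ialg_\cQ(\cW)$, lying over $\cW$. For $A\in\cW$, the endomorphism operad of $R\otimes A\in\cW_R$ has spaces of operations
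\[\Map_\cW(A^{\otimes r},R\otimes A)\simeq\Map_\cV(R^\vee,\End_A(r)).\]
As $R$ varies, this is the image of $\End_A$ under the right adjoint of $C\colon\Fun(\cA,\cS)\to\cV$. By adjunction, our functor identifies the two spaces of structures on $A$. It is therefore an equivalence on spaces of objects. Replacing $\cW$ by $\Fun(\Delta^1,\cW)$ with the pointwise tensor product shows the same for spaces of arrows.

(2) The left-hand side is the end of $\ialg_{\cQ_R\otimes\cP_{R'}}(\cW_{R\otimes R'})$ over $(R,R')\in\cA\times\cA$. The functor $\otimes\colon\cA\times\cA\to\cA$ is left adjoint to the diagonal. So restriction along the diagonal is left adjoint to restriction along $\otimes$, and the end becomes $\int_R\ialg_{\cQ_R\otimes\cP_R}(\cW_R)$.

(3) By (1) and (2), restriction from $C(\cQ\otimes\cP')$-algebras to $C(\cQ\otimes\cP)$-algebras is an equivalence for every $\cW$. Take for $\cW$ the symmetric sequences in $\cV$ with Day convolution. The free algebra on $\bu$ placed in arity $1$ is the underlying symmetric sequence of the operad, and the claim follows.
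\end{proof}

If $C\cQ$ is dualizable, then $\cQ\to yC\cQ$ is an equivalence on chains. By the proposition we may then identify $\cQ$ with the Hopf operad $C\cQ$, also inside tensor products. From now on a formula such as $\cQ\otimes\cP\simeq\cR$ means an equivalence of the Hopf operads of chains.

\subsection{Euclidean operads}

Let $\cO$ be a reduced Hopf operad. For $r\geq 0$ we have a commutative square
\begin{equation}\label{eq:FN}
\vcenter{\xymatrix{
\bigoplus_{i=1}^r\cO(r)\otimes\cO(2)\ar[r]\ar[d] & \cO(r+1)\ar[d]\\
\bigoplus_{i=1}^r\cO(r)\ar[r] & \cO(r).
}}
\end{equation}
On the $i$th summand the top map is $f\otimes g\mapsto f(x_1,\dots,g(x_i,x_{r+1}),\dots,x_r)$. The right map substitutes the unit for $x_{r+1}$. The left map comes from the counit $\cO(2)\to\bu\simeq\cO(1)$, and the bottom map is the sum. For $r=0,1$ the square is always a pushout.

\begin{defn}
Put $L_\cO=\cofib(\cO(2)\to\bu)$. The operad $\cO$ is \defterm{Euclidean} if $L_\cO$ is invertible and \eqref{eq:FN} is a pushout for every $r$. A family $\cQ$ is Euclidean if $C\cQ$ is, and we put $L_\cQ=L_{C\cQ}$.
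\end{defn}

Morphisms of bases preserve Euclidean operads. If $\cO$ is Euclidean, the fiber of $\cO(r+1)\to\cO(r)$ is $(\cO(r)\otimes L_\cO[-1])^{\oplus r}$. Induction on $r$ gives the following.

\begin{lm}\label{lm:cells}
Each term of a Euclidean operad $\cO$ is a finite iterated extension of tensor powers of $L_\cO[-1]$. In particular, $\cO$ is dualizable.\qed
\end{lm}

\begin{example}
The operad $\E_m$ is Euclidean with $L=\bu[m]$. This is clear for $m=0$. For $m\geq1$, the homotopy fiber of $\E_m(r+1)\to\E_m(r)$ is the complement of $r$ points in $\mathbb{R}^m$ \cite{FN}. On fibers over $\E_m(r)$, the top map of \eqref{eq:FN} is the inclusion of small spheres around these points. Coning off the spheres gives a contractible space, so the square is a pushout already in spaces.
\end{example}

\begin{lm}\label{lm:homology}
Let $\cO$ be a reduced Hopf operad over $\Mod_k$ or $\Gr(\Mod_k)$, with homology $H$. Suppose that $H(2)$ has a homogeneous basis $\mu,\lambda$ with $\mu(x,1)=x$ and $\lambda(x,1)=0$. Then $\cO$ is Euclidean if and only if the maps $H(r)^{\oplus(r+1)}\to H(r+1)$,
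\begin{equation}\label{eq:basis}
(f_0,\dots,f_r)\longmapsto\mu(f_0,x_{r+1})+\sum_{i=1}^r f_i(x_1,\dots,\lambda(x_i,x_{r+1}),\dots,x_r),
\end{equation}
are bijective. This is the case if $H\cong\PP_d$.
\end{lm}
\begin{proof}
The hypothesis implies that $L_\cO$ is invertible. On homology, the right vertical map of \eqref{eq:FN} has the section $f_0\mapsto\mu(f_0,x_{r+1})$, and the map between the vertical fibers is the sum over $i$ in \eqref{eq:basis}. This proves the criterion.

The module $\PP_d(r+1)$ is spanned by products of Lie words. By the Jacobi identity, a Lie word of length at least two which contains $x_{r+1}$ is a combination of words $\lambda(x_{i_1},\lambda(\dots,\lambda(x_{i_s},x_{r+1})))$. Hence for $\PP_d$ the map \eqref{eq:basis} is a surjection between free modules of rank $(r+1)!$, and so it is bijective.
\end{proof}

In particular, $\PP_d$ is Euclidean with $L=k[d]$, and $\PP_d^{\gr}$ is Euclidean with $L=k[d](1)$. Here is a converse.

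\begin{prop}\label{prop:recognition}
Let $\cO$ be a Euclidean operad over $\cV$ and $d\in\Z$.
\begin{enumerate}
\item If $\cV=\Gr(\Mod_k)$ and $L_\cO\simeq k[d](1)$, then $\cO\simeq\PP_d^{\gr}$ as Hopf operads.
\item If $\cV=\Mod_k$, $L_\cO\simeq k[d]$ and $d\neq0,1$, then $H_\bullet(\cO)\cong\PP_d$.
\end{enumerate}
\end{prop}
\begin{proof}
In both cases the map $\bu\to L_\cO$ is zero, so Lemma \ref{lm:homology} applies with $\lambda$ of degree $d-1$. By \eqref{eq:basis}, $H(r)$ is free of rank $r!$, with a basis of composites of $\mu$ and $\lambda$. Hence $H$ is a Hopf operad. It is graded by the number of occurrences of $\lambda$, which we call the weight: this is the given grading in case (1), and the degree divided by $d-1$ in case (2). We check the relations of $\PP_d$ one weight at a time.

The weight $0$ part of $H(r)$ has rank one, and substituting the unit for all variables identifies it with $k$. So $\mu$ is commutative, associative and unital. We have $\lambda^{(12)}=\epsilon\lambda$ for some $\epsilon\in k$ with $\epsilon^2=1$. The grading and the counit force $\Delta\mu=\mu\otimes\mu$ and $\Delta\lambda=\lambda\otimes\mu+\mu\otimes\lambda$.

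The weight $1$ part of $H(3)$ has the basis
\[a=\lambda(x_1,x_2)x_3,\qquad b=\lambda(x_2,x_3)x_1,\qquad c=\lambda(x_3,x_1)x_2.\]
The coordinates of an element are found by substituting the unit for one variable. This gives $\lambda(x_1x_2,x_3)=\epsilon c+b$, which is the Leibniz rule.

Put $J_{ijl}=\lambda(\lambda(x_i,x_j),x_l)$. The weight $2$ part of $H(3)$ has the basis $J_{231},J_{312}$, so $J_{123}=uJ_{231}+vJ_{312}$ for some $u,v\in k$. Let $\eta=(-1)^{d-1}$ and $e*e'=e\otimes e'+\eta\, e'\otimes e$. The component of $\Delta J_{123}$ of weight $(1,1)$ is $(\lambda\circ_1\mu)*(\mu\circ_1\lambda)=(\epsilon c+b)*a$. Permuting cyclically, the components for $J_{123},J_{231},J_{312}$ are
\[\epsilon\, c*a+\eta\, a*b,\qquad \epsilon\, a*b+\eta\, b*c,\qquad \epsilon\, b*c+\eta\, c*a.\]
The elements $a*b$, $b*c$, $c*a$ are linearly independent, so $\eta=u\epsilon$, $\epsilon=v\eta$ and $u\eta+v\epsilon=0$. Therefore $\epsilon=-\eta=(-1)^d$ and $u=v=-1$. These are the symmetry of the bracket and the Jacobi identity.

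We obtain a surjection of Hopf operads $\PP_d\to H$, which is an isomorphism by comparison of ranks. This proves (2).

Call an object of $\Gr(\Mod_k)$ \emph{pure} if it is a finite sum of objects $k[w(d-1)](w)$. Pure objects are closed under tensor products, and the mapping spaces between them are discrete. So homology is a symmetric monoidal equivalence from pure objects to an ordinary category of bigraded modules. Hopf operads with pure terms, and maps between them, are thus determined by their homology. This proves (1).
\end{proof}

\section{Additivity}

\subsection{The invariants $K(p)$}

Let $\cU=\Fun(\cA,\Sp)$ with the pointwise smash product. The functor $C$ extends to a morphism of bases $C\colon\cU\to\cV$. Fix a family $\cQ$, and write $\cQ[S]=\Sigma^\infty_+\cQ(S)\in\cU$ for a finite set $S$. We identify $r$ with $\{1,\dots,r\}$. The square \eqref{eq:FN} can be formed with the objects $\cQ[r]$; let $N_r\in\cU$ be its total cofiber. Then \eqref{eq:FN} is a pushout for $C\cQ$ if and only if $CN_r=0$.

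Let $\cQ_R^\otimes$ be the $\infty$-category of operators of $\cQ_R$. Its objects are the pointed finite sets $S_+$, and the space of morphisms over $f\colon S_+\to T_+$ is $\prod_{j\in T}\cQ_R(f^{-1}j)$. Let $\cF$ be the $\infty$-category of functors to $\Sp$ from the total space of the coCartesian fibration over $\cA$ with fibers $\cQ_R^\otimes$. We give it the pointwise smash product. An object $G\in\cF$ has a value $G(S)\in\cU$ at each $S_+$. We need three kinds of objects:
\[
t(T)=\bS^{\oplus T},\qquad h_S(T)=\Sigma^\infty_+\Map_{\cQ^\otimes}(S_+,T_+),\qquad
F_S(T)=\bigoplus_{f\colon S\to T}\ \bigotimes_{j\in T}\cQ[f^{-1}j].
\]
Here $t$ is pulled back from the functor $\Sigma^\infty$ on pointed finite sets, and $F_S$ is the quotient of $h_S$ by the components of those maps which send some element of $S$ to the base point. Forgetting the operations gives a map $F_r\to t^{\otimes r}$. It is an equivalence for $r=1$, since $\cQ$ is reduced.

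For $X\in\cU$, the Yoneda lemma gives $\Map(h_S\otimes X,G)\simeq\Map(X,G(S))$. The object $F_S$ is the total cofiber of the cube $(h_{S'})_{S'\subset S}$ formed by precomposition with inert maps. Therefore
\[\Map(F_S\otimes X,G)\simeq\Map(X,\crs_SG),\]
where the \defterm{cross effect} $\crs_SG$ is the total fiber of the cube $(G(S'))_{S'\subset S}$ of inert maps. Cross effects preserve colimits. By induction on the size of $S$, they jointly detect zero objects.

The functor $t\otimes-\colon\cU\to\cF$ preserves limits and colimits. We denote its left adjoint by $\Phi$.

\begin{lm}\label{lm:Phi}
The functor $\Phi$ has the following properties.
\begin{enumerate}
\item $\Phi(G\otimes X)\simeq\Phi G\otimes X$ for $X\in\cU$. The spectrum $(\Phi G)(R)$ is the value, on the restriction of $G$, of the left adjoint to $t\otimes-\colon\Sp\to\Fun(\cQ_R^\otimes,\Sp)$.
\item The counit $\Phi t\to\bS$ is an equivalence, and $\Phi F_r=0$ for $r\geq2$.
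\item If $C(G(S))=0$ for all $S$, then $C\Phi G=0$.
\end{enumerate}
\end{lm}
\begin{proof}
The functor $G\mapsto(G(r))_{r\geq0}$ is conservative, preserves colimits and has a left adjoint. So $G$ is the geometric realization of its monadic resolution, whose terms are $G_{j+1}=\bigoplus_rh_r\otimes G_j(r)$, with $G_{-1}=G$. By adjunction,
\[\Phi(h_S\otimes X)\simeq t(S)^\vee\otimes X=X^{\oplus S},\]
and the same formula holds for a fixed $R$. The comparison maps in (1) are thus equivalences on the generators $h_S\otimes X$, and hence on all objects. The formula also identifies $\Phi F_S$ with the total cofiber of the cube $(\bS^{\oplus S'})_{S'\subset S}$, which gives (2). In (3), induction on $j$ shows that $C$ kills every $G_j(r)$, so it kills every $\Phi G_{j+1}$.
\end{proof}

\begin{lm}\label{lm:generation}
For $r\geq1$, the cofiber of $F_r\to t^{\otimes r}$ lies in the subcategory $\cF_{<r}$ generated under colimits by the objects $F_q\otimes X$ with $1\leq q<r$ and $X\in\cU$.
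\end{lm}
\begin{proof}
Both $F_q(T)$ and $t^{\otimes q}(T)$ are sums over maps $q\to T$, and inert maps act by projections. So $\crs_T$ is the sum over surjections. For $T=q$ both cross effects are $\Sigma^\infty_+S_q$. Hence the cofiber $G$ in question satisfies $\crs_sG=0$ unless $1\leq s<r$, and so does every object of $\cF_{<r}$.

The inclusion of $\cF_{<r}$ has a right adjoint. Let $G'$ be the cofiber of the counit at $G$. It has the same vanishing property. It is also right orthogonal to $\cF_{<r}$, so its remaining cross effects vanish. Thus $G'=0$.
\end{proof}

\begin{defn}
For $p\geq1$ put $K(p)=K_\cQ(p)=\Phi(t^{\otimes p})$. For $G\in\cF$, let
\[\theta_G\colon\Phi(G\otimes t)\longrightarrow K(2)\otimes\Phi G\]
be adjoint to the composite $G\otimes t\to t\otimes t\otimes\Phi G\to t\otimes K(2)\otimes\Phi G$ of two units of the adjunction. For $G=t^{\otimes p}$ we denote it by $\theta_p\colon K(p+1)\to K(2)\otimes K(p)$.
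\end{defn}

\begin{prop}\label{prop:criterion}
We have $CK(2)\simeq L_\cQ$. Moreover, $CN_r=0$ for all $r$ if and only if $C\theta_p$ is an equivalence for all $p$.
\end{prop}
\begin{proof}
For $r\geq1$ we construct a square in $\cF$
\begin{equation}\label{eq:Fsquare}
\vcenter{\xymatrix{
\bigoplus_{i=1}^rF_r\otimes\cQ[2]\ar[r]\ar[d] & F_{r+1}\ar[d]\\
\bigoplus_{i=1}^rF_r\ar[r] & F_r\otimes t.
}}
\end{equation}
The morphisms $(r+1)_+\to r_+$ which fix $1,\dots,r$ and send $r+1$ to $i$ form the space $\cQ(2)$. The top map is precomposition with them. The right map precomposes with the unique morphism over the inclusion $r_+\to(r+1)_+$, and records the image of $r+1$ in the factor $t$. The left map is the projection, and the bottom map records the image of $i$. The square commutes canonically, since the endomorphisms of $r_+$ over the identity form a contractible space.

The value of \eqref{eq:Fsquare} at $T$ splits as a sum over pairs $(f\colon r\to T,\ j\in T)$, where $j$ is the recorded element. The summand of $(f,j)$ is the square \eqref{eq:FN} for the set of inputs $f^{-1}j$, tensored with the operations over the other points of $T$. So the total cofiber $M_r$ of \eqref{eq:Fsquare} has values
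\begin{equation}\label{eq:M}
M_r(T)\simeq\bigoplus_{(f,j)}N_{\# f^{-1}j}\otimes\bigotimes_{l\neq j}\cQ[f^{-1}l].
\end{equation}
Since $N_0=N_1=0$, we get $M_1=0$. Applying $\Phi$ to \eqref{eq:Fsquare} for $r=1$ gives $K(2)\simeq\cofib(\cQ[2]\to\bS)$, which is the first claim.

Put $\Theta(G)=C(\fib\theta_G)$. This functor preserves colimits, satisfies $\Theta(G\otimes X)\simeq\Theta(G)\otimes CX$, and vanishes on $F_1\simeq t$. Let $r\geq2$, and suppose that $CN_q=0$ and $\Theta(F_q)=0$ for $1\leq q<r$. We claim that
\begin{equation}\label{eq:induction}
\Theta(t^{\otimes r})\simeq\Theta(F_r)\simeq CN_r.
\end{equation}
The first equivalence follows from Lemma \ref{lm:generation}. For the second, $\Phi$ kills $F_r$ and $F_{r+1}$, so
\[\Theta(F_r)\simeq C\Phi(F_r\otimes t)\simeq C\Phi M_r.\]
We have $\crs_1M_r=M_r(1)=N_r$, which gives a map $t\otimes N_r\to M_r$. In terms of \eqref{eq:M}, it is the inclusion of the summands for which $f$ is constant with value $j$. Every other summand has a factor $N_q$ with $q<r$ and is killed by $C$. Lemma \ref{lm:Phi} now gives $C\Phi M_r\simeq C\Phi(t\otimes N_r)\simeq CN_r$.

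By \eqref{eq:induction} and induction on $r$, all $CN_r$ vanish if and only if all $\Theta(t^{\otimes r})$ vanish.
\end{proof}

\subsection{Additivity for Euclidean operads}

\begin{prop}\label{prop:multiplicative}
For families $\cP$ and $\cQ$ there are equivalences
\[K_\cP(p)\otimes K_\cQ(p)\simeq K_{\cP\otimes\cQ}(p)\]
which identify $\theta_p^\cP\otimes\theta_p^\cQ$ with $\theta_p^{\cP\otimes\cQ}$.
\end{prop}
\begin{proof}
Define $\cF'$ in the same way as $\cF$, using the $\infty$-categories $\cP_R^\otimes\times\cQ_R^\otimes$. Let $t'=t\boxtimes t\in\cF'$ and let $\Phi'$ be the left adjoint of $t'\otimes-$. Define $\theta'$ from the units of this adjunction as above. By checking on the generators $(h_S\boxtimes h_T)\otimes X$, we see that $\Phi'$ is computed separately for each $R$, and that the external product of the units induces an equivalence $\Phi'(G\boxtimes G')\simeq\Phi G\otimes\Phi G'$. Hence
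\[\Phi'(t'^{\otimes p})\simeq K_\cP(p)\otimes K_\cQ(p),\qquad \theta'_p\simeq\theta_p^\cP\otimes\theta_p^\cQ.\]

The universal bifunctor $b\colon\cP_R^\otimes\times\cQ_R^\otimes\to(\cP_R\otimes\cQ_R)^\otimes$ covers the smash product of pointed sets, so $b^*t\simeq t'$. Applying $b^*$ to the unit $G\to t\otimes\Phi G$ and passing to adjoints gives a map $\beta_G\colon\Phi'b^*G\to\Phi G$. By construction $\beta$ matches the units of the two adjunctions. Since $b^*$ is monoidal, $\beta$ intertwines $\theta'$ and $\theta$. It remains to prove that $\beta_G$ is an equivalence for $G=t^{\otimes p}$.

We may fix $R$ and omit it from the notation. We have to show that for every spectrum $X$ the map
\begin{equation}\label{eq:restriction}
b^*\colon\Map(t^{\otimes p},t\otimes X)\longrightarrow\Map(t'^{\otimes p},t'\otimes X)
\end{equation}
is an equivalence. Let $\cE$ be the $\infty$-category of triples $(V,W,V^{\otimes p}\to W)$ with $V,W\in\Sp$. It has finite products, and the projection to $\Sp\times\Sp$ preserves and detects them.

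Recall that $\cO$-algebras in a Cartesian monoidal $\infty$-category are $\cO$-monoids, i.e.\ functors on $\cO^\otimes$ satisfying the Segal condition \cite[Proposition 2.4.2.5]{HA}. So the universal property of $\cP\otimes\cQ$ says that $b^*$ is an equivalence from $(\cP\otimes\cQ)$-monoids to functors on $\cP^\otimes\times\cQ^\otimes$ which are monoids in each variable. Apply this to both $\cE$ and $\Sp\times\Sp$. A monoid in $\cE$ is a pair of monoids $V,W$ in $\Sp$ together with an arbitrary natural transformation $V^{\otimes p}\to W$. Hence the map induced on the fibers over the pair of monoids $(t,t\otimes X)$ is \eqref{eq:restriction}, and it is an equivalence.
\end{proof}

\begin{thm}\label{thm:euclidean}
For families $\cP$ and $\cQ$ over any base, $L_{\cP\otimes\cQ}\simeq L_\cP\otimes L_\cQ$. The family $\cP\otimes\cQ$ is Euclidean if and only if both $\cP$ and $\cQ$ are.
\end{thm}
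\begin{proof}
By Proposition \ref{prop:criterion}, a family is Euclidean if and only if all $CK(p)$ are invertible and all $C\theta_p$ are equivalences. So Proposition \ref{prop:multiplicative} gives the formula for $L$ and the ``if'' direction.

Conversely, suppose $\cP\otimes\cQ$ is Euclidean. The objects $CK_\cP(p)$ and $CK_\cQ(p)$ are invertible, since their tensor product is. Put $f=C\theta_p^\cP$ and $g=C\theta_p^\cQ$. The equivalence $f\otimes g$ factors both as $(f\otimes1)(1\otimes g)$ and as $(1\otimes g)(f\otimes1)$. Cancelling the invertible tensor factors, we see that $f$ has a right inverse and a left inverse. The same holds for $g$.
\end{proof}

\subsection{Additivity for Poisson algebras}

\begin{thm}\label{thm:poisson}
Let $\cQ$ be a family over $\Mod_k$ and let $m,n\in\Z$. The following are equivalent:
\begin{enumerate}
\item $\cQ$ is Euclidean with $L_\cQ\simeq k[m]$.
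\item $\cQ\otimes\PP_n^{\gr}\simeq\PP_{m+n}^{\gr}$.
\item $\cQ\otimes\PP_n\simeq\PP_{m+n}$.
\end{enumerate}
These conditions hold if $H_\bullet(C\cQ)\cong\PP_m$, and for $m\neq0,1$ only in that case. They give, for every base $\cW$ under $\Mod_k$, a symmetric monoidal equivalence
\[\ialg_{\PP_{m+n}}(\cW)\simeq\ialg_\cQ(\ialg_{\PP_n}(\cW)).\]
\end{thm}
\begin{proof}
Assume (1) and place $\cQ$ in weight $0$. By Theorem \ref{thm:euclidean} over $\Gr(\Mod_k)$, the operad $\cQ\otimes\PP_n^{\gr}$ is Euclidean with $L\simeq k[m+n](1)$. Proposition \ref{prop:recognition} gives (2). Forgetting the grading, which commutes with $\otimes$ by Lemma \ref{lm:basechange}, gives (3). If (3) holds, then $\cQ\otimes\PP_n$ is Euclidean and $L_\cQ[n]\simeq k[m+n]$, so Theorem \ref{thm:euclidean} gives (1).

The claims about homology are Lemma \ref{lm:homology} and Proposition \ref{prop:recognition}(2). The last claim is Proposition \ref{prop:algebras}.
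\end{proof}

Condition (1) does not involve $n$. It holds for $\cQ=\PP_m$, so $\PP_m\otimes\PP_n\simeq\PP_{m+n}$ for all integers $m$ and $n$.

Equip $\ialg_\Lie$ with the Cartesian monoidal structure, and identify it with $\ialg_{\Lie_n}$ by a shift. Let $\Sym\colon\ialg_\Lie\to\ialg_{\PP_n}$ be the left adjoint to the forgetful functor.

\begin{prop}\label{prop:diagrams}
Suppose $\cQ$ satisfies the conditions of Theorem \ref{thm:poisson}, and take the equivalence coming from (2). It preserves underlying commutative algebras. Moreover, there is a symmetric monoidal equivalence $\ialg_\Lie\simeq\ialg_\cQ(\ialg_\Lie)$, and the two equivalences commute with the functors $\Sym$ and with their right adjoints.
\end{prop}
\begin{proof}
The underlying commutative algebra is obtained by restriction along
\[\Comm\longrightarrow\PP_n^{\gr}\longrightarrow\cQ\otimes\PP_n^{\gr}\simeq\PP_{m+n}^{\gr}.\]
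The source and the target are pure in the sense of the proof of Proposition \ref{prop:recognition}. On homology there is only one map of graded Hopf operads between them, so the composite is the standard map.

Call a $\PP_n^{\gr}$-algebra $A$ in $\Gr(\cW)$ \emph{linear} if its underlying commutative algebra is freely generated by the weight $-1$ part $A_{-1}$. The functor $A\mapsto A_{-1}$ takes values in $\Lie_n$-algebras. Since $\PP_n=\Comm\circ\Lie_n$, its left adjoint is $\mathfrak{g}\mapsto\Sym(\mathfrak{g}(-1))$. The unit of this adjunction is an equivalence, and the counit is an equivalence exactly on linear algebras. So $\ialg_\Lie(\cW)$ is the full subcategory of linear algebras. This subcategory is closed under tensor products. Its monoidal structure is Cartesian, because $\bu=\Sym(0)$ is terminal in it and $(A\otimes B)_{-1}\simeq A_{-1}\oplus B_{-1}$. In these terms $\Sym$ is the symmetric monoidal functor $A\mapsto|A|$.

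By condition (2) we have an equivalence
\[\ialg_{\PP^{\gr}_{m+n}}(\Gr(\cW))\simeq\ialg_\cQ(\ialg_{\PP^{\gr}_n}(\Gr(\cW)))\]
which commutes with $|-|$. It preserves underlying commutative algebras, so it restricts to linear algebras. This gives the equivalence for Lie algebras and its compatibility with $\Sym$. The last claim follows by passing to right adjoints.
\end{proof}

\begin{remark}
The non-unital algebras of \cite{Sa}, with their tensor product, are the same as augmented algebras. As $\ialg_\cQ(\cD_{/\bu})\simeq\ialg_\cQ(\cD)_{/\bu}$, the equivalence of Theorem \ref{thm:poisson} holds for them too.
\end{remark}

\section{Quantization}

In this section we show that every Euclidean operad has a canonical filtration, and we compute tensor products of these filtrations.

Let $\Euc(\cV)$ be the space of Euclidean Hopf operads over $\cV$. Let $\Euc^{\fil}(\cV)$ and $\Euc^{\gr}(\cV)$ be the spaces of Euclidean Hopf operads over $\Fil(\cV)$ and $\Gr(\cV)$ for which $L$ has the form $V(1)$ with $V\in\cV$. By Theorem \ref{thm:euclidean}, both are preserved by tensoring with a point of $\Euc(\cV)$.

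A filtered object is \defterm{finite} if it is a finite iterated extension of objects $V(w)$. A finite object vanishes if its associated graded does, and it has the form $V(1)$ if its associated graded does. Together with Lemma \ref{lm:cells}, this gives the following.

\begin{lm}\label{lm:filtered}
A filtered Hopf operad lies in $\Euc^{\fil}(\cV)$ if and only if its terms are finite and its associated graded lies in $\Euc^{\gr}(\cV)$.\qed
\end{lm}

\subsection{The operad $\BD_0$}

We need a version of $\BD_0$ over the sphere spectrum. The construction below is a space-level form of the atomic complex of the braid arrangement, cf.\ \cite{Yu}, with the usual cocompositions of graphs.

\begin{prop}\label{prop:BD0}
There is an operad $\BD_0\in\Euc^{\fil}(\Sp)$ with $L\simeq\bS(1)$ and $|\BD_0|\simeq\E_0$.
\end{prop}
\begin{proof}
For a finite set $S$, consider the poset of simple graphs $G$ with vertex set $S$. Let $\rk G$ be the rank of the subgroup $W_G\subset\Z^S$ spanned by the vectors $e_i-e_j$ for the edges $ij$ of $G$. Let $X(S)$ be the nerve of this poset modulo the nerve of the subposet of graphs with at least one edge. Filter it by giving a simplex $G_0\subset\dots\subset G_q$ the weight $-\rk G_q$. The rank is subadditive, so union of graphs makes $X(S)$ a commutative monoid in filtered pointed simplicial sets.

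For $A\subset S$, let $G|_A$ be the restriction of $G$ to $A$. Let $G/A$ be the simple graph on $(S\setminus A)\sqcup\{*\}$ formed by the images of the remaining edges. Both operations preserve unions. The group $W_G$ surjects onto $W_{G/A}$ with kernel containing $W_{G|_A}$, so $\rk(G/A)+\rk(G|_A)\leq\rk G$. We obtain maps of filtered monoids
\[X(S)\longrightarrow X((S\setminus A)\sqcup\{*\})\wedge X(A),\]
which are strictly coassociative, counital and equivariant. The filtrations are finite and by subcomplexes, so these smash products are the derived ones. Hence the duals $\BD_0(S)=(\Sigma^\infty X(S))^\vee$ form a reduced Hopf operad in $\Fil(\Sp)$.

The space $X(S)$ is the smash product of copies of $\Delta^1$, pointed at $1$, with one copy for each pair of elements of $S$. It is contractible if $S$ has at least two elements, so $|\BD_0|\simeq\E_0$.

Apart from the base point, $X(S)$ has one cubical cell for each graph $G$, of weight $-\rk G$. Its cellular chain algebra is the exterior algebra on the edges $\omega_{ij}$. In the associated graded, the differential deletes those edges whose removal does not change the partition $\pi$ of $S$ into connected components. By the crosscut theorem and Folkman's theorem \cite{Fo}, applied to the partition lattice, the summand indexed by $\pi$ has free homology of rank $\prod_{B\in\pi}(\#B-1)!$, concentrated in the degree of the spanning forests. So $H_\bullet(\gr X(r);\Z)$ is free of rank $r!$, and it is generated as an algebra by the $\omega_{ij}$. The boundaries of triangles give the Arnold relations. By comparison of ranks, the homology is the Arnold algebra \cite{Ar}.

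The cocomposition sends $\omega_{ij}$ to $1\otimes\omega_{ij}$ if $i,j\in A$, and otherwise to the image edge tensored with $1$. Up to an even regrading this is the standard description of the dual of $\PP_2$ \cite{Si}. Thus the integral homology of $\gr\BD_0$ is $\PP_0^{\gr}$. Integral homology detects equivalences of finite spectra, so Lemmas \ref{lm:homology} and \ref{lm:filtered} finish the proof.
\end{proof}

By base change we regard $\BD_0$ as an operad over $\Fil(\cV)$ for any $\cV$.

\subsection{Additivity for Beilinson--Drinfeld algebras}

Let $\Fil^2(\cV)$ be the base of $\Z^2$-filtered objects. Left Kan extensions along $w\mapsto(w,0)$, $(0,w)$ and $(w,w)$ are fully faithful morphisms of bases $\Fil(\cV)\to\Fil^2(\cV)$. We denote them by
\[X\mapsto X^{\hbar_1},\qquad X\mapsto X^{\hbar_2},\qquad X\mapsto X^{\hbar_1\hbar_2}.\]
Under the Rees construction they substitute $\hbar_1$, $\hbar_2$ and $\hbar_1\hbar_2$ for $\hbar$.

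\begin{thm}\label{thm:twoparameters}
For $\cP,\cQ\in\Euc^{\fil}(\cV)$ there are natural equivalences
\[\cP\otimes|\cQ|\simeq|\cP|\otimes\cQ,\qquad \cP^{\hbar_1}\otimes\cQ^{\hbar_2}\simeq(|\cP|\otimes\cQ)^{\hbar_1\hbar_2}.\]
\end{thm}
\begin{proof}
By Theorem \ref{thm:euclidean}, the operad $\cP^{\hbar_1}\otimes\cQ^{\hbar_2}$ is Euclidean with $L$ of the form $V(1,1)$. The image of $X\mapsto X^{\hbar_1\hbar_2}$ contains $L$ and is closed under tensor products, shifts and extensions. By Lemma \ref{lm:cells} it contains all terms of the operad. Hence $\cP^{\hbar_1}\otimes\cQ^{\hbar_2}\simeq\cR^{\hbar_1\hbar_2}$ for a unique filtered Hopf operad $\cR$.

Now apply the left Kan extensions along the two projections $\Z^2\to\Z$, i.e.\ set $\hbar_2=1$ or $\hbar_1=1$. By Lemma \ref{lm:basechange} we get $\cP\otimes|\cQ|\simeq\cR\simeq|\cP|\otimes\cQ$.
\end{proof}

\begin{cor}\label{cor:canonical}
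The map $|-|\colon\Euc^{\fil}(\cV)\to\Euc(\cV)$ is an equivalence, with inverse $-\otimes\BD_0$.
\end{cor}
\begin{proof}
For $\cQ\in\Euc(\cV)$ we have $|\cQ\otimes\BD_0|\simeq\cQ\otimes\E_0\simeq\cQ$. For $\cP\in\Euc^{\fil}(\cV)$ the theorem gives $|\cP|\otimes\BD_0\simeq\cP\otimes\E_0\simeq\cP$.
\end{proof}

For $n\geq0$ we put $\BD_n=\E_n\otimes\BD_0$. Over a ring $k$ this is the usual Beilinson--Drinfeld operad. Indeed, the usual operad is given by the differential $d\mu=\hbar\lambda$ for $n=0$, by the Poincar\'e--Birkhoff--Witt filtration for $n=1$, and by the Postnikov filtration $\tau_{\geq w(n-1)}$ for $n\geq2$. In each case it is a finite filtration of $\E_n$ with associated graded $\PP_n^{\gr}$, so Lemma \ref{lm:filtered} and Corollary \ref{cor:canonical} apply.

\begin{cor}\label{cor:BD}
Over any base, $\BD_m^{\hbar_1}\otimes\BD_n^{\hbar_2}\simeq\BD_{m+n}^{\hbar_1\hbar_2}$ for all $m,n\geq0$.
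\end{cor}
\begin{proof}
Use Theorem \ref{thm:twoparameters} and the Dunn--Lurie equivalence $\E_m\otimes\E_n\simeq\E_{m+n}$ \cite[Theorem 5.1.2.2]{HA}.
\end{proof}

\subsection{Additivity over the sphere spectrum}

Over an arbitrary base put $\PP_0^{\gr}=\gr\BD_0$ and $\PP_0=|\PP_0^{\gr}|$. Over a ring this is the old operad, by Proposition \ref{prop:recognition}. A graded object $X$ has a split filtration, with associated graded $X$ and underlying object $|X|$, and this defines a morphism of bases $\Gr(\cV)\to\Fil(\cV)$. Apply Theorem \ref{thm:twoparameters} and Corollary \ref{cor:canonical} to split filtrations and pass to the associated graded. We get natural equivalences
\begin{equation}\label{eq:unit}
\cP\otimes\PP_0\simeq|\cP|\otimes\PP_0^{\gr}\simeq\cP\qquad\text{for }\cP\in\Euc^{\gr}(\cV).
\end{equation}

\begin{prop}\label{prop:invertible}
For every base $\cV$, the map $\sigma=\E_1\otimes-$ is an autoequivalence of $\Euc^{\gr}(\cV)$.
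\end{prop}
\begin{proof}
By \eqref{eq:unit} it is enough to find $\cR\in\Euc(\cV)$ with $\E_1\otimes\cR\simeq\PP_0$, since $\cR\otimes-$ is then inverse to $\sigma$. If $\cV$ is a base under $\Mod_\Z$, we can take $\cR=\PP_{-1}$ by Theorem \ref{thm:poisson}.

Next let $\cV=\Sp$. For a connective $\E_\infty$-ring $A$ write $M(A)=\Euc^{\gr}(\Mod_A)$. By Lemma \ref{lm:basechange}, $\sigma$ is a natural endomorphism of $M$. The Postnikov tower of $\bS$ consists of square-zero extensions \cite[Corollary 7.4.1.28]{HA}, so
\[\tau_{\leq j}\bS\simeq\tau_{\leq j-1}\bS\times_{\Z\oplus\pi_j\bS[j+1]}\Z,\qquad \bS\simeq\lim_j\tau_{\leq j}\bS.\]
The functor sending a connective $\E_\infty$-ring to its $\infty$-category of perfect modules preserves pullbacks along maps surjective on $\pi_0$, and limits of Postnikov towers \cite[Sections 16.2 and 19.2]{SAG}. For perfect modules over the rings displayed, vanishing and invertibility are detected after base change to $\Z$. Hence so are finiteness of the set of weights in each arity and all the conditions defining $M$. It follows that $M$ preserves the displayed limits.

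We already know that $\sigma$ is an equivalence on $M(\Z)$ and on $M(\Z\oplus\pi_j\bS[j+1])$. By induction it is an equivalence on each $M(\tau_{\leq j}\bS)$, and therefore on $M(\bS)$.

For a general $\cV$, take for $\cR$ the base change of $|\sigma^{-1}\PP_0^{\gr}|$ from $\Sp$.
\end{proof}

\begin{defn}
For $n\in\Z$ put $\PP_n^{\gr}=\sigma^n\PP_0^{\gr}$ and $\PP_n=|\PP_n^{\gr}|$. A \defterm{quantization} of $\PP_n$ is a Hopf operad of the form $|\cP|$, where $\cP$ is a filtered Hopf operad with finite terms and $\gr\cP\simeq\PP_n^{\gr}$.
\end{defn}

The operad $\PP_n^{\gr}$ has $L\simeq\bu[n](1)$. So over a ring it is the classical Poisson operad, by Proposition \ref{prop:recognition}. For $n\geq0$ it is $\gr\BD_n$.

\begin{thm}\label{thm:anybase}
Let $\cQ$ be a family over any base and let $m,n\in\Z$. Then $\cQ\otimes\PP_n\simeq\PP_{m+n}$ if and only if $C\cQ$ is a quantization of $\PP_m$. In particular, $\PP_m\otimes\PP_n\simeq\PP_{m+n}$, and there is a symmetric monoidal equivalence
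\[\ialg_{\PP_{m+n}}\simeq\ialg_{\PP_m}(\ialg_{\PP_n}).\]
\end{thm}
\begin{proof}
Each of the two conditions implies that $\cQ$ is Euclidean, by Theorem \ref{thm:euclidean} and Lemma \ref{lm:filtered} respectively. So assume that it is.

By Lemma \ref{lm:filtered} and Corollary \ref{cor:canonical}, the only filtered operad which can exhibit $C\cQ$ as a quantization is $\cQ\otimes\BD_0$. Hence $C\cQ$ is a quantization of $\PP_m$ if and only if $\cQ\otimes\PP_0^{\gr}\simeq\PP_m^{\gr}$. The map $\sigma$ is invertible and commutes with $\cQ\otimes-$, so this is equivalent to $\cQ\otimes\PP_n^{\gr}\simeq\PP_{m+n}^{\gr}$. Finally, by \eqref{eq:unit}, two points of $\Euc^{\gr}(\cV)$ are equivalent if and only if their underlying Hopf operads are. This proves the first claim.

The split filtration exhibits $\PP_m$ as a quantization of itself, and Proposition \ref{prop:algebras} gives the statement about algebras.
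\end{proof}

\begin{remark}
Over a ring, every Euclidean operad with $L\simeq\bu[m]$ is a quantization of $\PP_m$, by Theorems \ref{thm:poisson} and \ref{thm:anybase}. We do not know whether this holds over every base.
\end{remark}

\end{document}
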